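\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\XC}{\mathcal{X}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\Cur}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\PSL}{\mathrm{PSL}_2(\CC)}

\title{What is the shape of a random flat sphere\\ with many cone singularities?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study flat cone spheres with several fixed positive angle defects and $n$ equal small ones.
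We prove that, as $n\to\infty$, Brownian motion in Thurston's complex hyperbolic metric on their moduli space converges to the Ricci flow, and that Thurston's volume satisfies a large deviation principle governed by Hamilton's entropy.
We then find the limit law of a random flat cone sphere for every list of fixed defects.
The limit is either a Ricci soliton or a Weil--Petersson random spherical cone metric.
\end{abstract}

\section{Introduction}

A \textit{flat cone sphere} is a sphere glued from finitely many Euclidean triangles.
A vertex of total angle $2\pi(1-\mu)$ is a cone singularity with angle defect $2\pi\mu$, and we call $\mu$ its \textit{weight}.
The weights add up to $2$.
In this paper they are all positive, so our spheres are surfaces of convex polyhedra.

Thurston~\cite{Th}, following Deligne and Mostow~\cite{DM}, equipped the moduli space of unit area flat cone spheres with given weights with a complex hyperbolic metric.
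Its volume is finite and was computed by McMullen~\cite{Mc}, so one can ask what a random flat cone sphere looks like.
Rukhovich~\cite{Ru} found a recurrence, in the number of singularities, for the law of the distance between two of them.
Fu~\cite{Fu} studied the mean number of saddle connections of given length.
Both works concern a fixed list of weights.
Rafi and Zorich~\cite{RZ} described random flat spheres with many singularities of angle $\pi$ and one of very large angle.
For many small negative defects, Sauvaget~\cite{Sa} gave the heuristic that the singularities spread out to form a hyperbolic metric, and conjectured that the Weil--Petersson form arises in this limit.

Our aim is to find the limit of Thurston's moduli space, both of its volume and of its Brownian motion, when the number of singularities tends to infinity.
The Brownian motion becomes the Ricci flow.
The random surface has a limit law, but the limit need not have constant curvature.

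Let us describe the setup.
Fix $k\ge0$ and weights $1>\beta_1\ge\dots\ge\beta_k>0$ of the \textit{distinguished} singularities, such that $m=2-\sum\beta_a$ is positive.
Add $n$ \textit{small} singularities of weight $\eps=m/n$.
Denote by $\MC_n$ the labeled moduli space and by $\PP_n$ Thurston's volume on it, normalized to a probability measure.
Let $\Delta$ be the Laplace--Beltrami operator of Thurston's metric with holomorphic sectional curvature $-4$.

All the $\MC_n$ map to one space.
Let $S$ be the Riemann sphere, and let $\Cur$ be the set of positive measures on $S$ of mass $2$ whose atoms are all less than $1$, with the weak topology.
Each $\kappa\in\Cur$ determines a conformal metric $g_\kappa$ of unit area with curvature measure $2\pi\kappa$, and every closed convex surface of unit area arises in this way~\cite{Re}.
We write $\nu$ for the area measure of $g_\kappa$.
A \textit{state} is a tuple $\xi=(x_1,\dots,x_k,\lambda)$ of $k$ points of $S$, not necessarily distinct, and a probability measure on $S$, such that
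\[\kappa=\sum_a\beta_a\delta_{x_a}+m\lambda\in\Cur .\]
Denote by $\XC$ the space of states and by $\SC=\XC/\PSL$ the space of \textit{shapes}.
A point of $\MC_n$ gives a shape in which $\lambda$ is uniform on the small singularities.
Convergence of shapes implies Gromov--Hausdorff convergence of the surfaces with their distinguished points (Section~\ref{sec:coord}).

Away from the distinguished points the Gaussian curvature is $K=2\pi m\,d\lambda/d\nu$, with mean $\overline K=2\pi m$.
Up to a constant change of time, Hamilton's normalized Ricci flow~\cite{Ha} is
\[\partial_tg=(1-K/\overline K)\,g .\]
Accordingly, by a \textit{Ricci flow} we mean a continuous path of states $\xi_t$ such that the points $x_a$ do not move, $\lambda_t$ is absolutely continuous for almost all $t$, and
\begin{equation}\label{rf}
\nu_t=\nu_0+\int_0^t(\nu_s-\lambda_s)\,ds .
\end{equation}
For $k=0$, the classical solution with smooth initial metric of nonnegative curvature is such a path.

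\begin{theorem}\label{thm1}
There is a unique Ricci flow $(\xi_t)_{t\ge0}$ starting from any given state $\xi_0$.
Suppose that states $\xi_0^n\to\xi_0$ represent points of $\MC_n$.
Then the Brownian motions on $\MC_n$ with generators $\Delta/(4n)$ started at these points can be represented by paths of states $\xi^n_t$ with the following property.
For every $T$, the path $\xi^n$ is defined on $[0,T]$ with probability tending to one, and
\[\xi^n_t\to\xi_t\quad\text{uniformly on $[0,T]$, in probability.}\]
In particular, the distance functions of the random polyhedra converge to those of the Ricci flow uniformly on $[0,T]\times S\times S$, in probability.
\end{theorem}

\textit{Hamilton's entropy} of a shape is the relative entropy of curvature with respect to area,
\[H=\Ent(\lambda\,|\,\nu)=\int \frac{K}{\overline K}\log\frac{K}{\overline K}\,d\nu\in[0,\infty].\]
It is infinite if $\lambda$ is not absolutely continuous.
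The next theorem identifies $-H$ as the Boltzmann entropy of Thurston's volume.

\begin{theorem}\label{thm2}
The sets $\{H\le c\}\subset\SC$ are compact, and for every Borel set $B\subset\SC$
\[-\inf_{\operatorname{int}B}(H-\min H)\le\liminf_{n\to\infty}\frac{\log\PP_n(B)}n\le\limsup_{n\to\infty}\frac{\log\PP_n(B)}n\le-\inf_{\overline B}(H-\min H).\]
Moreover, $H$ does not increase along any Ricci flow.
\end{theorem}

For smooth metrics of positive curvature the last assertion is Hamilton's entropy estimate~\cite{Ha}.
Here it follows from the reversibility of Brownian motion.

The limit of $\PP_n$ depends on the sign of $\gamma=\beta_1-\beta'$, where $\beta'=\beta_2+\dots+\beta_k$ and absent weights are read as $0$.
Note that $m-\gamma=2(1-\beta_1)>0$.
For $\gamma\ge0$ define $s\ge0$ and a surface of revolution by
\begin{equation}\label{sol}
\coth\frac s2-\frac2s=\frac\gamma m,\qquad
g=\frac{dx^2}{\ell(x)^2}+\ell(x)^2d\alpha^2,\qquad
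\ell(x)^2=\frac{4\pi m}{s}\left(x-\frac{e^{sx}-1}{e^s-1}\right),
\end{equation}
where $x\in[0,1]$, $\alpha\in\RR/\mathbb Z$, and the case $s=0$ is understood as a limit.
This is the shrinking Ricci soliton with cone points of weights $\beta_1$ and $\beta'$ at $x=0$ and $x=1$.
Its curvature is constant only if $\gamma=0$.

If $\gamma<0$, then $k\ge3$.
By Troyanov~\cite{Tr} and Luo--Tian~\cite{LT}, for any $k$ distinct points of $S$ there is exactly one conformal metric of unit area and constant curvature with cone points of weights $\beta_a$ at these points.
Thus $\MC_{0,k}$ is the moduli space of such spherical cone metrics.
Its \textit{Weil--Petersson metric} is dual to the $L^2$ norm of quadratic differentials with respect to the spherical metric, as in the hyperbolic case~\cite{ST}.

\begin{theorem}\label{thm3}
The measures $\PP_n$ converge weakly on $\SC$.
\begin{enumerate}
\item If $\gamma\ge0$, the limit is concentrated on the soliton~\eqref{sol}.
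The first distinguished singularity is at $x=0$, and all the others merge at $x=1$.
\item If $\gamma<0$, the Weil--Petersson volume of the moduli space of spherical cone metrics with weights $\beta_1,\dots,\beta_k$ is finite, and the limit is this volume normalized to a probability measure.
\end{enumerate}
\end{theorem}

In particular we obtain the limit of the length distribution of~\cite{Ru}, see Section~\ref{sec:ex}.
We do not treat negative defects or unequal small defects.

Ricci flows with cone points or with rough initial data were constructed analytically in~\cite{Yin,MRS,Ri}, and the point of Theorem~\ref{thm1} is the passage to the limit.
Phong, Song, Sturm and Wang~\cite{PSSW} found the threshold $\gamma=0$, and the same merging of cone points, in the long time behaviour of the conical flow.
We do not use their result.
Other links between the Ricci flow and probability are the stochastic representation of Neel and Popescu~\cite{NP} and the randomly forced flow of Dub\'edat and Shen~\cite{DS}.
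A deterministic approximation of the flow by circle packings is given in~\cite{GJL}.
Closest in spirit to Theorem~\ref{thm2} is Berman's construction of K\"ahler--Einstein metrics from point processes~\cite{Be}, which uses a different ensemble and has a different rate function.

\section{Conformal coordinates}\label{sec:coord}

In this section we express Thurston's metric and volume through the positions of the singularities on $S$.
Throughout, $n$ is large, so that $\eps$ is the smallest weight, and $c,C$ are positive constants independent of $n$.

Let $g_0$ be the round metric of unit area and $\sigma$ its area measure.
We use the chordal distance and the normalized Laplacian
\[d(x,y)=\frac{|x-y|}{\sqrt{(1+|x|^2)(1+|y|^2)}}\le1,\qquad D=(1+|z|^2)^2\partial\dbar .\]
Under $\sigma$ the function $d(x,\cdot)^2$ is uniform on $[0,1]$.
We identify functions with measures using $\sigma$.
For a positive measure $\kappa$ put $U_\kappa(x)=-\int\log d(x,y)^2\,d\kappa(y)\ge0$, so that $DU_\kappa=\kappa(S)-\kappa$.
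For $\kappa\in\Cur$ we have
\[g_\kappa=Fg_0,\qquad\nu=F\sigma,\qquad F=e^{U_\kappa}/A,\qquad A=A(\kappa)=\int e^{U_\kappa}d\sigma\ge1 .\]

The set $\Cur$ is open in the compact space of positive measures of mass $2$.
For each compact $\KC\subset\Cur$ there are $r>0$ and $\theta\in[\frac34,1)$ such that all $\kappa\in\KC$ satisfy
\begin{equation}\label{nonconc}
\kappa(B)\le\theta\quad\text{for every open ball $B$ of radius $r$.}
\end{equation}
Put $\theta'=(1+\theta)/2$.
Jensen's inequality on the ball of radius $r$ around $x$ gives, for $0\le\kappa'\le\kappa$,
\begin{equation}\label{jensen}
\exp\Big(\frac{\theta'}\theta U_{\kappa'}(x)\Big)\le C\Big(1+\int d(x,y)^{-2\theta'}d\kappa'(y)\Big).
\end{equation}
Hence $e^{U_\kappa}$ is bounded in $L^{\theta'/\theta}$ on $\KC$.
Since $U_\kappa\in L^1$ depends continuously on $\kappa$, so do $A$ and $F\in L^1$.
Reshetnyak's convergence theorem~\cite{Re}, \cite[\S6]{Tr2} states that if $\kappa_j\to\kappa$ in $\Cur$, then the distance functions of $e^{U_{\kappa_j}}g_0$ converge uniformly to that of $e^{U_\kappa}g_0$.
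The same therefore holds for $g_{\kappa_j}$.

The group $\PSL$ acts properly on $\Cur$.
Indeed, a divergent sequence of M\"obius maps has a subsequence converging to a constant outside one point, and it turns a convergent sequence in $\Cur$ into one whose limits have an atom greater than $1$.
So $\SC$ is locally compact and metrizable.

Put $N=k+n$ and $(\mu_1,\dots,\mu_N)=(\beta_1,\dots,\beta_k,\eps,\dots,\eps)$.
Then $\MC_n$ is the quotient by $\PSL$ of the space of configurations of distinct points $z_1,\dots,z_N\in S$, and $\kappa=\sum\mu_i\delta_{z_i}$.
We write
\[d_{ij}=d(z_i,z_j),\qquad U_i=-\sum_{j\ne i}\mu_j\log d_{ij}^2 .\]
Let $f=\prod(z-z_i)^{-\mu_i}$, the product being over the finite $z_i$, and let $\mathbf A=\int|f|^2d^2z$.
Thurston's linear coordinates are $N-2$ periods of $f\,dz$, and they are holomorphic in the $z_i$.
The area $\mathbf A$ is a Hermitian form in these coordinates, and the K\"ahler form of Thurston's metric is $\omega=-i\partial\dbar\log\mathbf A$, see~\cite{DM,Th}.

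When all $z_i$ are finite, a covector on $\MC_n$ is a form $p=\sum p_i\,dz_i$ with $\sum p_iz_i^j=0$ for $j=0,1,2$.
The next proposition says that Thurston's metric is of Weil--Petersson type, compare~\cite{Wa}.
We include a proof because we need the constant.

\begin{proposition}\label{cometric}
Let $\nu=\rho\,d^2z$ and $q=\sum p_i/(z-z_i)$. Then
\begin{equation}\label{wp}
|p|^2=\frac1{\pi^2}\int\frac{|q|^2}{\rho}\,d^2z .
\end{equation}
\end{proposition}

\begin{proof}
Let $v\in\CC^N$ and let $V\in C_c^\infty(\CC)$ be equal to $v_i$ near $z_i$.
The substitution $z\mapsto z+tV$ shows that the area at the configuration $(z_i+tv_i)$ is $\int|f|^2|E_t|^2(|1+t\partial V|^2-|t\dbar V|^2)\,d^2z$, where $E_t=\prod\big(1+t\frac{V-v_i}{z-z_i}\big)^{-\mu_i}$.
Therefore, with norms taken in $L^2(\nu)$,
\[|v|^2=\|\dbar V\|^2-\operatorname{Var}_\nu(w_V),\qquad w_V=\partial V-\sum\mu_i\frac{V-v_i}{z-z_i}.\]
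If $V'$ vanishes near all the $z_i$, then $w_{V'}=\partial(\rho V')/\rho$ has mean zero and $V'$ lies in the kernel of this Hermitian form.
That is, $\langle\dbar V,\dbar V'\rangle=\langle w_V,w_{V'}\rangle$ for all $V$.

Choose such $V'_j$ so that $\dbar(V-V_j')$ tends to the component $b$ of $\dbar V$ orthogonal to all $\dbar V'$.
Then $w_{V-V'_j}$ tends to a function $w\in L^2(\nu)$ orthogonal to all $w_{V'}$.
So $w$ is holomorphic off the $z_i$, and square integrability makes it constant.
Hence $|v|=\|b\|$.
The orthogonal complement of all $\dbar V'$ consists of the functions $\overline q/\rho$ with $q$ holomorphic off the $z_i$ and $\int|q|^2/\rho<\infty$.
These are exactly the $q$ in the statement, and $\int q\,\dbar V\,d^2z=-\pi p(v)$.
Thus $|v|^2=\sup_p\pi^2|p(v)|^2/\int|q|^2\rho^{-1}$, which is dual to~\eqref{wp}.
\end{proof}

We now lift Brownian motion to configurations.
For $y\in\CC$ consider the meromorphic vector field
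\[V_y(x)=\frac{(1+x\overline y)^3}{(1+|y|^2)(y-x)},\qquad\text{for which}\quad
\frac{|V_y(x)|}{1+|x|^2}=\frac{(1-d(x,y)^2)^{3/2}}{d(x,y)} .\]
The second formula shows that this family is rotation equivariant up to unimodular factors.
So
\[\LC=\sum_{i,j}a_{ij}\partial_i\dbar_j,\qquad a_{ij}=\int V_y(z_i)\overline{V_y(z_j)}\,\frac{d\sigma(y)}{F(y)}\]
is a rotation invariant elliptic operator on the configuration space.
The integrals converge because $1/F=A\prod d(\cdot,z_i)^{2\mu_i}$.
They are smooth in the configuration, as one sees by a substitution that translates a neighborhood of each $z_i$.

The difference $V_y(x)-(1+|y|^2)^2/(y-x)$ is a quadratic polynomial in $x$.
Hence~\eqref{wp} reads $|p|^2=\sum a_{ij}p_i\overline p_j$.
The projection to $\MC_n$ is holomorphic and the metric is K\"ahler, so \textit{$\LC$ acts as $\Delta/4$ on functions pulled back from $\MC_n$.}

Write $\Gamma(g)=\sum a_{ij}\,\partial_ig\,\dbar_jg$ for real $g$.
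For a function of one point we have
\begin{equation}\label{bi}
\LC\,g(z_i)=\frac{b_i}{\mu_i}Dg(z_i),\qquad
b_i=A\int(1-u)^3\prod_{j\ne i}d(y,z_j)^{2\mu_j}\,\mu_iu^{\mu_i-1}d\sigma(y),\quad u=d(y,z_i)^2 .
\end{equation}
Since $\mu_iu^{\mu_i-1}d\sigma$ is a probability measure, $b_i\le A$.

\begin{proposition}\label{volume}
Up to a constant factor, Thurston's volume is the quotient $Q_n$, by a fixed Haar measure on $\PSL$, of the invariant measure
\[\widehat Q_n=A^{2-N}\prod_{i=1}^Ne^{U_i}\,\sigma^{\otimes N}.\]
\end{proposition}

\begin{proof}
This is a form of Varchenko's determinant formula~\cite{Va}.
Put $z_N=\infty$.
Each period $w$ satisfies $\sum\partial_iw=0$ and $(z_i-z_j)\partial_i\partial_jw=\mu_j\partial_iw-\mu_i\partial_jw$.
So its gradient solves a Fuchsian system of rank $N-2$, whose residue along $z_i=z_j$ has trace $-\mu_i-\mu_j$.
Thus the Jacobian of the periods is a constant times $\prod_{i<j<N}(z_i-z_j)^{-\mu_i-\mu_j}$.
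Thurston's volume is the quotient by $\CC^\times$ of $\mathbf A^{2-N}$ times Lebesgue measure in the periods.
It is therefore the quotient of the M\"obius invariant measure $\mathbf A^{2-N}\prod_{i<j\le N}|z_i-z_j|^{-2(\mu_i+\mu_j)}\prod d^2z_i$.
This measure equals $\pi^2\widehat Q_n$, because $\pi A=\mathbf A\prod(1+|z_i|^2)^{\mu_i}$.
\end{proof}

\section{Weak solutions of the Ricci flow}

In this section we prove uniqueness of the flow and a criterion for recognizing it.
We write $l_t$ for the density of $\lambda_t$ with respect to $\sigma$, so that~\eqref{rf} reads $\partial_tF_t=F_t-l_t$.

\begin{lemma}\label{unique}
Two Ricci flows on $[0,\tau]$ with the same initial state $\xi_0$ coincide.
If $\tau\le T$, the measures $\kappa_t$ lie in a compact set $\KC_0\subset\Cur$ depending only on $\xi_0$ and $T$.
\end{lemma}

\begin{proof}
For two flows we have $D(\log F-\log F')=-m(l-l')\in L^1$ at almost all times.
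Kato's inequality, $\int\operatorname{sign}(u)Du\,d\sigma\le0$ whenever $Du\in L^1$ (see~\cite{BS}), gives $\int\operatorname{sign}(F-F')(l-l')\,d\sigma\ge0$.
Hence $\frac d{dt}\|F-F'\|_1\le\|F-F'\|_1$, and the flows coincide.

Next, $F_t\le e^TF_0$.
Since $\int U_{\kappa_t}d\sigma=2$, the set $\{U_{\kappa_t}>M\}$ has $\sigma$-measure at most $2/M$.
For some $M=M(\xi_0,T)$ its $\nu_t$-measure is therefore at most $1/2$, and then $A(\kappa_t)\le2e^M$.
So $U_{\kappa_t}\le U_{\kappa_0}+C$ almost everywhere.
The measures of mass $2$ satisfying this inequality form a closed set, and their atoms do not exceed those of $\kappa_0$.
\end{proof}

\begin{lemma}\label{criterion}
Let $\xi_t$, $t\in[0,\tau]$, be a continuous path of states with constant $x_a$.
Put $j_t=A(\kappa_t)e^{-U_{\kappa_t}}\lambda_t$.
Suppose that $\langle\lambda_t,U_{\kappa_t}\rangle<\infty$ for almost all $t$, and that for all smooth $g$ and all $t$
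\begin{equation}\label{heat}
\langle\lambda_t-\lambda_0,g\rangle=\frac1m\int_0^t\langle j_s,Dg\rangle\,ds .
\end{equation}
Then $\xi_t$ is a Ricci flow.
\end{lemma}

\begin{proof}
For $\delta>0$ the quadratic form $I_\delta(t)=\langle\lambda_t,e^{\delta D}U_{\lambda_t}\rangle$ has a smooth nonnegative symmetric kernel.
By~\eqref{heat}, $I_\delta'=\frac2m\langle j_t,1-e^{\delta D}\lambda_t\rangle$.
Also $I_\delta(t)\le\langle\lambda_t,U_{\lambda_t}\rangle+\delta$, because $DU_{\lambda_t}\le1$.
So for almost every $t_0$ the integral $\int_{t_0}^\tau\langle j_t,e^{\delta D}\lambda_t\rangle dt$ stays bounded as $\delta\to0$.
But $e^{\delta D}\lambda_t\to\infty$ almost everywhere with respect to the singular part of $\lambda_t$, and $j_t$ is equivalent to $\lambda_t$ whenever $\langle\lambda_t,U_{\kappa_t}\rangle<\infty$.
By Fatou's lemma the singular part vanishes for almost all $t$.

Taking $g=U_{\psi\sigma}$ with smooth $\psi\ge0$ in~\eqref{heat}, we get $U_{\kappa_t}-U_{\kappa_0}=\int_0^t(j_s(S)-l_s/F_s)\,ds$ in $L^1$.
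Thus $F_0\exp(-\int_0^tl_s/F_s\,ds)=y_tF_t$ for some positive numbers $y_t$.
At almost every point of $S$ the left side is absolutely continuous in $t$ with derivative $-y_tl_t$.
Hence $y_tF_t=F_0-\int_0^ty_sl_s\,ds$.
Integration over $S$ gives $y_t=e^{-t}$, and~\eqref{rf} follows.
\end{proof}

\section{Proof of Theorem 1}

Let $\xi^n_t$ be the state of the diffusion with generator $\LC/n$.
By Section~\ref{sec:coord} it represents the required Brownian motion for as long as it is defined.
Fix $T$ and a compact neighborhood $\KC\subset\Cur$ of the set $\KC_0$ from Lemma~\ref{unique}.
Let $\tau_n$ be the minimum of $T$ and the exit time of $\kappa^n_t$ from the interior of $\KC$.

No collision occurs up to $\tau_n$.
Indeed, $\log|z_i-z_j|^2$ is pluriharmonic, so
\begin{equation}\label{logdrift}
\LC\log d_{ij}^2=-b_i/\mu_i-b_j/\mu_j .
\end{equation}
For fixed $n$ this drift is bounded before $\tau_n$.
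Since $\log d_{ij}^2\le0$, its local martingale part is bounded above, and so it has a finite limit.
Thus $d_{ij}$ stays away from zero.
From now on we stop the process at $\tau_n$.

The main point is that $b_i$ is usually close to $1/F$ evaluated at a fixed small scale around $z_i$.
This fails inside dense clusters of singularities, so we must show that little time is spent in them.
Take $\theta,\theta'$ as in~\eqref{nonconc} and~\eqref{jensen}, and put
\[\vartheta=1-\theta/\theta',\qquad R_i=\sum_{j\ne i}\mu_jd_{ij}^{-2\theta'}\ge1,\qquad
\Pi^\delta_\kappa(x)=\exp\int2\log(d(x,y)+\delta)\,d\kappa(y).\]
The function $\Pi^\delta$ is continuous in $(x,\kappa)$ and decreases pointwise to $e^{-U_\kappa}$ as $\delta\to0$.
We postpone the proof of the next lemma to Section~\ref{sec:rate}.

\begin{lemma}\label{key}
For every small singularity $i$, every configuration with $\kappa\in\KC$ and every $\delta\in(0,\frac12)$,
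\begin{equation}\label{keyest}
U_i\le CR_i^\vartheta,\qquad |b_i-A\,\Pi_\kappa^\delta(z_i)|\le C(\delta R_i)^\vartheta+C\eps\log(1/\delta).
\end{equation}
Moreover, $\EE\int_0^{\tau_n}R_i^\vartheta\,dt\le C$.
The constants depend only on $\beta$, $\KC$ and $T$.
\end{lemma}

Let $g$ be a smooth function on $S$.
For a distinguished point, the drift and the quadratic variation of $g(z_a)$ are $O(1/n)$ by~\eqref{bi}.
For the small ones, since $n\eps=m$,
\begin{equation}\label{ito}
\langle\lambda^n_t-\lambda_0^n,g\rangle=\frac1m\int_0^{t\wedge\tau_n}\frac1n\sum_{i>k}b_i\,Dg(z_i)\,ds+M_t,
\end{equation}
where $M$ is a martingale whose quadratic variation grows at the rate $\frac2n\Gamma(\langle\lambda^n,g\rangle)$.
In the round norm $|a_{ii}|\le A/\eps$.
For $i\ne j$,
\[|a_{ij}|\le A\int\frac{d\sigma(y)}{d(y,z_i)\,d(y,z_j)}\le C(1-\log d_{ij}).\]
So this rate is at most $Cn^{-2}\sum_{i>k}(1+U_i)$, and Lemma~\ref{key} gives $\EE\sup_tM_t^2\le C/n$.

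The drift in~\eqref{ito} is bounded, so the pairs $(\xi^n,\tau_n)$ are tight in $C([0,T],\XC)\times[0,T]$.
Let $(\xi,\tau)$ be a subsequential limit in law.
Its distinguished points are constant, and $\xi_t=\xi_\tau$ for $t\ge\tau$.
By~\eqref{ito}, Lemma~\ref{key} and the continuity of $A$ and $\Pi^\delta$,
\[\EE\sup_{t\le T}\Big|\langle\lambda_t-\lambda_0,g\rangle-\frac1m\int_0^{t\wedge\tau}A(\kappa_s)\langle\lambda_s,\Pi^\delta_{\kappa_s}Dg\rangle\,ds\Big|\le C\delta^\vartheta .\]
Let $\delta\to0$ and let $g$ run over a countable set dense in $C^2(S)$.
By dominated convergence, \eqref{heat} holds on $[0,\tau]$ almost surely.
Also $-\log\Pi^\delta_{\kappa^n}(z_i)\le U_i+2\eps\log(1/\delta)$.
Averaging over $i>k$, using Lemma~\ref{key}, and letting first $n\to\infty$ and then $\delta\to0$, we get $\EE\int_0^\tau\langle\lambda_t,U_{\kappa_t}\rangle dt<\infty$.

By Lemma~\ref{criterion}, $\xi$ is a Ricci flow on $[0,\tau]$, so $\kappa_T=\kappa_\tau\in\KC_0$ by Lemma~\ref{unique}.
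On the event $\tau_n<T$ the measure $\kappa_T^n$ lies in the closed set $\partial\KC$, which is disjoint from $\KC_0$.
So the probability of this event tends to zero, and $\tau=T$.
This proves that a Ricci flow exists on $[0,T]$.
By its uniqueness the whole sequence converges to it in probability.
The statement about distances follows from Reshetnyak's theorem. \qed

\section{Diffusion rate of a small singularity}\label{sec:rate}

\begin{proof}[Proof of Lemma~\ref{key}]
Inequality~\eqref{jensen} for $\kappa'=\kappa-\eps\delta_{z_i}$ gives
\begin{equation}\label{UR}
e^{-U_i}\ge cR_i^{\vartheta-1},
\end{equation}
and in particular $U_i\le CR_i^\vartheta$.

Rotate so that $z_i=0$.
Let $u=d(y,0)^2$ and $G(y)=\prod_{j\ne i}d(y,z_j)^{2\mu_j}\le1$.
The function $(1+|y|^2)^{2-\eps}G(y)$ is subharmonic, and $1+|y|^2=1/(1-u)$.
Therefore
\begin{equation}\label{circle}
\text{the mean of $G$ over a circle $u=\mathrm{const}$ is at least $(1-u)^2e^{-U_i}$.}
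\end{equation}
By~\eqref{bi} this gives $b_i\ge(1-5\eps)Ae^{-U_i}$.

The ball $u\le\delta^2$ has mass $\delta^{2\eps}$ for the measure $\eps u^{\eps-1}d\sigma$, and $G\le\delta^{-2\eps}\Pi^\delta_\kappa(z_i)$ on it.
Hence $b_i\le A(\Pi_\kappa^\delta(z_i)+1-\delta^{2\eps})$.
Finally, $\Pi^\delta_\kappa\le16$ and
\[\Pi_\kappa^\delta(z_i)\le e^{-U_i}\exp\Big(2\delta\sum_{j\ne i}\mu_j/d_{ij}\Big)\le e^{-U_i}e^{2\delta R_i},\]
so $\Pi_\kappa^\delta(z_i)-e^{-U_i}\le16\min(1,2\delta R_i)$.
These bounds prove~\eqref{keyest}.

For the last assertion fix $j\ne i$, and write $d=d_{ij}$ and $Y=\log d^2$.
In the round norm both $\partial_iY$ and $\partial_jY$ have length $\sqrt{1-d^2}/d$.
If $\sqrt u\le d/4$, the round length of $V_y$ is at least $0.9/\sqrt u$ at $z_i$ and at most $1/(3\sqrt u)$ at $z_j$.
Restricting the integral defining $\Gamma(Y)$ to these $y$ and using~\eqref{circle}, we get
\[\Gamma(Y)\ge\frac{1-d^2}{4d^2}\int_{\sqrt u\le d/4}Au^{\eps-1}G\,d\sigma\ge\frac c\eps\,e^{-U_i}(1-d^2)\,d^{2\eps-2}.\]
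Put $\eta=(1-\theta')/2$.
For large $n$ we have $2\eta+2\eps-2\le-2\theta'$.
Together with~\eqref{logdrift} this gives
\[\frac1n\LC\,d^{2\eta}=\frac\eps m\,d^{2\eta}\big(\eta^2\Gamma(Y)+\eta\LC Y\big)\ge c\,e^{-U_i}d^{-2\theta'}-C .\]
Since $0\le d^{2\eta}\le1$, It\^o's formula and localization yield $\EE\int_0^{\tau_n}e^{-U_i}d_{ij}^{-2\theta'}dt\le C$.
Summing over $j$ with weights $\mu_j$, we obtain $\EE\int_0^{\tau_n}e^{-U_i}R_i\,dt\le C$.
Now apply~\eqref{UR}.
\end{proof}

\section{Proof of Theorem 2}

We use two lemmas whose proofs are given in Section~\ref{sec:coll}.
For $\delta>0$ put
\[J_\delta=\prod_{i\ne j}\max(1,\delta/d_{ij})^{2\mu_j}.\]

\begin{lemma}\label{near}
Consider points $z_i$ with positive weights $\mu_i$, either on $S$ or on the flat cylinder $\CC/2\pi i\mathbb Z$.
Let $E$ be the set of configurations satisfying~\eqref{nonconc}, and let $\delta\le r/2$.
Let $w_i\ge0$ be bounded functions, each supported in a set of diameter at most $10$.
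Then, with integrals taken against area and with $C=C(r,\theta)$,
\[\int_EJ_\delta\prod_iw_i(z_i)\le\prod_i\Big(\int w_i+C\delta^2\sup w_i\Big).\]
\end{lemma}

\begin{lemma}\label{tight}
For every $M$ there is a compact set $\SC_M\subset\SC$ such that $Q_n(\SC\setminus\SC_M)\le e^{-Mn}$ for all large $n$.
\end{lemma}

Fix a state $\xi$ with data $\lambda,\kappa,\nu,A$.
We claim that, as a neighborhood $O$ shrinks to $\xi$,
\begin{equation}\label{local}
\limsup_n\frac1n\log\widehat Q_n(O)\quad\text{and}\quad\liminf_n\frac1n\log\widehat Q_n(O)\quad\text{both tend to }-H(\xi).
\end{equation}
Choose $r,\theta$ so that~\eqref{nonconc} holds near $\xi$.
Put $U^\delta_\kappa(x)=-\int\log\max(d(x,y),\delta)^2d\kappa(y)$.
This function is continuous in $(x,\kappa)$ and satisfies $e^{U^\delta_\kappa}\le r^{-4}\delta^{-2\theta}$.
A configuration with curvature $\kappa^n$ satisfies
\begin{equation}\label{sandwich}
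\delta^4\prod_ie^{U^\delta_{\kappa^n}(z_i)}\le\prod_ie^{U_i}\le J_\delta\prod_ie^{U^\delta_{\kappa^n}(z_i)} .
\end{equation}

For the upper bound fix $\psi\in C(S)$, $\delta\le r/2$ and $\eta>0$.
If $O$ is small, the density of $\widehat Q_n$ on $O$ is at most
\[Ce^{\eta N-n\langle\lambda,\psi\rangle}J_\delta\prod_iw(z_i),\qquad w=e^{U^\delta_\kappa+\psi}/A.\]
By Lemma~\ref{near},
\[\limsup_n\frac1n\log\widehat Q_n(O)\le\eta-\langle\lambda,\psi\rangle+\log\big(\langle\nu,e^\psi\rangle+C_\psi\delta^{2-2\theta}\big).\]
Let $\eta,\delta\to0$ and use $\Ent(\lambda|\nu)=\sup_\psi(\langle\lambda,\psi\rangle-\log\langle\nu,e^\psi\rangle)$.

For the lower bound we may assume $H(\xi)<\infty$.
Since $F\in L^p$ for some $p>1$, the entropy inequality gives $(p-1)\langle\lambda,\log F\rangle\le H(\xi)+\log\int F^pd\sigma<\infty$.
So $\Ent(\lambda|\sigma)=H(\xi)+\langle\lambda,U_\kappa\rangle-\log A$ is finite.
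The left inequality in~\eqref{sandwich} and Sanov's theorem, applied on arbitrarily small neighborhoods of $\xi$, give
\[\liminf_n\frac1n\log\widehat Q_n(O)\ge\langle\lambda,U^\delta_\kappa\rangle-\log A-\Ent(\lambda|\sigma).\]
Letting $\delta\to0$ completes the proof of~\eqref{local}.

Now we pass to the quotient, writing $[O]$ for the image of $O$ in $\SC$.
If $O$ is relatively compact, properness of the action gives $\widehat Q_n(O)\le CQ_n([O])$.
If a neighborhood of the identity in $\PSL$ maps $O'$ into $O$, then $Q_n([O'])\le C\widehat Q_n(O)$.
So~\eqref{local} also holds for $Q_n$ on $\SC$.
These local estimates and Lemma~\ref{tight} give the large deviation principle for $Q_n$ with rate $H$, and the compactness of the sets $\{H\le c\}$, see \cite[Theorem~4.1.11 and Lemma~1.2.18]{DZ}.
The entropy is finite when $\lambda=\sigma$ and the $x_a$ are distinct.
So $\frac1n\log Q_n(\SC)\to-\min H>-\infty$, and normalization gives the bounds for $\PP_n$.

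It remains to prove monotonicity.
Let $\xi_t$ be a Ricci flow and let $B'$ be a closed neighborhood of the shape of $\xi_t$.
Theorem~\ref{thm1} holds along any subsequence of initial conditions converging to $\xi_0$.
So the shape of $\xi_0$ has an open neighborhood $B$ such that, for large $n$, Brownian motion started anywhere in $B$ lies in $B'$ at time $t$ with probability at least $1/2$.
The heat kernel of $\MC_n$ is symmetric and has mass at most one.
Therefore $\PP_n(B')\ge\PP_n(B)/2$, which gives $\inf_{B'}H\le H(\xi_0)$.
By lower semicontinuity, $H(\xi_t)\le H(\xi_0)$.
The same argument applies from any starting time. \qed

\section{Near-collisions and long necks}\label{sec:coll}

\begin{proof}[Proof of Lemma~\ref{near}]
Order the indices by independent exponential clocks of rates $\mu_j$.
Let $j(i)$ be the earliest index $j$ with $d_{ij}<r$, where $j=i$ is allowed.
On $E$ each such $j$ is the earliest with probability at least $\mu_j/\theta$.
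By Jensen's inequality,
\[J_\delta\le\EE\prod_{i:\,j(i)\ne i}\max(1,\delta/d_{i\,j(i)})^{2\theta}.\]
Fix the order, and call $j$ a \textit{leader} if no earlier point lies at distance less than $r/2$ from $z_j$.
If $j(i)\neq i$ and $d_{i\,j(i)}<\delta$, then $j(i)$ is a leader earlier than $i$.
So the factor with index $i$ is at most
\[1+\sum_{j\text{ a leader earlier than }i}(\delta/d_{ij})^{2\theta}\,\mathbf 1_{d_{ij}<\delta}.\]
This expression depends only on $z_i$ and on earlier points.
Leaders are $r/2$-separated, so at most $C(r)$ of them lie near the support of $w_i$.
Hence its integral in $z_i$ against $w_i$ is at most $\int w_i+C\delta^2\sup w_i$.
Drop the restriction to $E$ and integrate from the latest point to the earliest.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tight}]
\textit{Cylindrical coordinates.}
Every $\kappa\in\Cur$ has a M\"obius image whose barycenter in $\RR^3$ is zero~\cite{DE,KM}.
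A measure of mass $2$ with zero barycenter and an atom of mass at least $1$ consists of two antipodal unit atoms.
So outside a fixed compact subset of $\SC$, every shape has a representative for which the balls $B_0,B_\infty$ of radius $10^{-3}$ around $0$ and $\infty$ both have mass greater than $3/4$.

Call a closed ball \textit{full} if its mass exceeds $3/4$.
No three full balls are pairwise disjoint.
Choose a singularity $z_p$ in a smallest full ball $B_p$ meeting $B_0$, and likewise $z_q\in B_q$ for $B_\infty$.
A full ball $B$ of radius at most $10^{-3}$ meets $B_0$ or $B_\infty$, say $B_0$.
Both $B$ and $B_p$ miss $B_\infty$, so they meet.
As $B$ is not smaller than $B_p$, the concentric ball $3B$ contains $z_p$.

Move $z_p,z_q$ to $0,\infty$ by a M\"obius map of bounded distortion, and put $\zeta=\log z$.
A ball of small radius $r$ in the cylinder lies in a spherical ball whose radius is at most $Cr$ times its distance to $\{0,\infty\}$.
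So~\eqref{nonconc} holds on the cylinder with $\theta=3/4$ and an absolute constant $r$.

Let $I$ be the set of indices other than $p$ and $q$, let $t_i=\log|z_i|$, and put
\[\Phi(t)=(2-2\mu_p)t-2\sum_{j\in I}\mu_j\max(t,t_j).\]
Off the points $t_j$ we have $\Phi'(t)=2\kappa\{|z|>e^t\}-2$.
So $\Phi$ is concave and attains its maximum at some $t_o$ with $o\in I$.
Normalize $z_o=1$ and put $\Psi=\Phi-\Phi(0)$ and $\Lambda=\int e^\Psi dt\ge1$.
Concavity gives $\Lambda\ge|t|/(1-\Psi(t))$, that is,
\begin{equation}\label{decay}
\Psi(t)\le1-|t|/\Lambda .
\end{equation}
If $\Lambda\le L$, it follows that the sets $\{|z|>e^{2L}\}$ and $\{|z|<e^{-2L}\}$ each have mass at most $1-1/(4L)$.
Together with~\eqref{nonconc} on the cylinder, this confines $\kappa$ to a compact subset of $\Cur$ independent of $n$.
So it suffices to show that the configurations as above with $\Lambda>L\ge1$ have $Q_n$-measure at most $C^NL^{6-N}$.

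\textit{The estimate.}
Write $|z-z_j|=\max(|z|,|z_j|)\,e_j(z)$.
Then $c\min(1,\operatorname{dist}(\zeta,\zeta_j))\le e_j(z)\le2$, and hence $\mathbf A\ge c\,e^{\Phi(0)}\Lambda$.
By the proof of Proposition~\ref{volume}, the density of $Q_n$ in the variables $\zeta_i$, $i\in I\setminus\{o\}$, is an absolute constant times
\begin{equation}\label{cyl}
\mathbf A^{2-N}\prod_{i\in I}\Big(e^{\Phi(t_i)}\prod_{j\in I\setminus\{i\}}e_j(z_i)^{-2\mu_j}\Big)\le C^N\Lambda^{2-N}J_{r/2}\prod_{i\in I}e^{\Psi(t_i)} ,
\end{equation}
where $J_{r/2}$ is computed on the cylinder.

Suppose that $a\ge1$ of the $t_i$ are positive, and let $t_*$ be one of them which is a median.
For $t>0$ we have $\Psi'(t)\le-2\eps\,\#\{j:0<t_j<t\}$.
Hence, with sums and products over this group of points,
\[\sum_i\Psi(t_i)\le-2\eps\sum_{i<j}|t_i-t_j|\le-\eps a\sum_i|t_i-t_*| .\]
Also $\sum_i\Psi(t_i)\le\Psi(t_*)$.
Averaging the two bounds and using~\eqref{decay}, we get
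\begin{equation}\label{group}
\prod_ie^{\Psi(t_i)}\le C\Lambda^2(1+|t_*|)^{-2}\prod_ie^{-\eps a|t_i-t_*|/2}.
\end{equation}
The same holds for the group of negative $t_i$.
The total power of $\Lambda$ in~\eqref{cyl} is then at most $\Lambda^{6-N}\le L^{6-N}$.

Since $\eps a\le2$, replacing all $t_i$ by their integer parts on the right of~\eqref{group} costs a factor $C^N$.
For fixed integer parts, the integral of $J_{r/2}$ is at most $C^N$ by Lemma~\ref{near}.
The sum over the integer parts in one group is at most $C(1+4/(\eps a))^a\le Ce^{4/\eps}\le C^N$.
Finally, there are at most $N^52^N$ choices of $p,q,o$, the two groups and their medians.
\end{proof}

\section{Minimum of the entropy}

In this section we find the most likely shape when $\gamma\ge0$.
We use the level set method of Talenti~\cite{Ta}; compare~\cite{FL} for its application to cone spheres.

\begin{proposition}\label{minimum}
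Let $\gamma\ge0$ and let $s$ be given by~\eqref{sol}.
Then every shape satisfies
\[H\ge H_*=\frac{s\gamma}{2m}-\log\frac{\sinh(s/2)}{s/2}.\]
Equality holds exactly for the shape described in the first part of Theorem~\ref{thm3}.
If $\gamma>0$, then $H_*>0$.
\end{proposition}

\begin{proof}
Let $H<\infty$.
As in the proof of Theorem~\ref{thm2}, $\Ent(\lambda|\sigma)<\infty$.
Since $1/d(x,\cdot)$ is integrable, the entropy inequality shows that $U_\lambda$ is bounded.
Put $x_1=\infty$ if $k\ge1$, and write $\nu=e^ud^2z$.
Then $\partial\dbar u=-\pi\kappa$ on $\CC$, and $u\to-\infty$ at infinity.

For $t<\sup u$ let $\Omega_t=\{u>t\}$, let $v(t)$ be its Euclidean area, and let $M(t)=\kappa(\Omega_t)$.
For $t_1<t_2<\sup u$ the truncation $w=\min((u-t_1)_+,t_2-t_1)$ lies in $W^{1,2}$, has compact support, and is constant near the atoms of $\kappa$.
Testing the equation against it gives
\begin{equation}\label{dirichlet}
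\int|\nabla w|^2=4\pi\int w\,d\kappa=4\pi\int_{t_1}^{t_2}M\,dt .
\end{equation}
The coarea formula and the Cauchy--Schwarz inequality, in the limit $t_2\to t_1$, give $\operatorname{Per}(\Omega_t)^2\le-4\pi Mv'$ for almost all $t$.
By the isoperimetric inequality, $v\le-Mv'$.
In particular $M>0$.

Put $h(z)=\nu\{u<u(z)\}\in[0,1]$.
Then
\begin{equation}\label{chain}
1=\int e^tv\,dt\le-\int e^tMv'\,dt\le\int_\CC M(u)\,d\nu=\int_\CC h\,d\kappa\le\beta'+m\langle\lambda,h\rangle ,
\end{equation}
where $M(t)=0$ for $t\ge\sup u$.
Thus $\langle\lambda,h\rangle\ge(1-\beta')/m=\frac12(1+\gamma/m)$.
Under $\nu$ the function $h$ is stochastically dominated by a uniform variable on $[0,1]$.
Therefore
\[H\ge s\langle\lambda,h\rangle-\log\langle\nu,e^{sh}\rangle\ge\frac s2\Big(1+\frac\gamma m\Big)-\log\frac{e^s-1}s=H_* .\]

Suppose that $H=H_*$.
Then $h$ is uniform under $\nu$, we have $d\lambda/d\nu=se^{sh}/(e^s-1)$, and equality holds throughout~\eqref{chain}.
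For $s=0$ this follows from $\lambda=\nu$ and $\langle\nu,h\rangle\le\frac12$.
So $x_2,\dots,x_k\in\CC$, the function $v$ is locally absolutely continuous below $\sup u$, and $M=-v/v'$ almost everywhere.
By~\eqref{dirichlet}, each truncation $w$ has the same Dirichlet energy $-4\pi\int_{t_1}^{t_2}v/v'\,dt$ as its symmetric decreasing rearrangement.

The theorem of Brothers and Ziemer~\cite{BZ} says that a compactly supported nonnegative function in $W^{1,2}$ with this property is a translate of its rearrangement, provided its distribution function is absolutely continuous between $0$ and its supremum.
Letting $t_1\to-\infty$ and $t_2\to\sup u$, we see that $u$ is radially decreasing.
The atoms $x_2,\dots,x_k$ must then lie at its center.

So the surface is one of revolution, and $x=h$ is the area of a cap around $x_1$.
Let $\ell(x)$ be the length of the boundary of this cap.
The Gauss--Bonnet formula gives
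\[(\ell^2)'=4\pi\Big(1-\beta_1-m\frac{e^{sx}-1}{e^s-1}\Big),\qquad\ell(0)=0 .\]
The equation for $s$ is equivalent to $1-\beta_1=m/s-m/(e^s-1)$, so the solution is~\eqref{sol}.

Conversely, \eqref{sol} has cone points of weights $\beta_1,\beta'$ and curvature $K=-\frac12(\ell^2)''=\overline Kse^{sx}/(e^s-1)$.
Integration gives $H=H_*$, and this is positive for $s>0$ because $K$ is not constant.
We also note that $\operatorname{Hess}(sx)=\frac s2(\ell^2)'g=(\overline K-K)g$, which is the soliton equation.
\end{proof}

\section{Proof of Theorem 3}

The first part follows from Theorem~\ref{thm2} and Proposition~\ref{minimum}.

Let $\gamma<0$.
The set $Z=\{H=0\}$ is compact and consists of the shapes of constant curvature.
Its open part $Z^\circ$, where the $x_a$ are distinct, is identified with $\MC_{0,k}$ by~\cite{Tr,LT}.
So $\min H=0$.
By Theorem~\ref{thm2}, closed sets disjoint from $Z$ have exponentially small probability.
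Let $\PP$ be a subsequential limit of $\PP_n$; it is a probability measure on $Z$.
We show that $\PP(Z^\circ)=1$ and that $\PP$ is proportional to the Weil--Petersson volume on $Z^\circ$.

\medskip
\textit{Integration by parts.}
The quotient $\widehat\MC_n=\{z\in S^N:\kappa\in\Cur\}/\PSL$ is a complex manifold which maps properly to $\SC$.
It contains $\MC_n$ as the complement of a divisor.
The local potential $-\log\mathbf A$ of $\omega$ is continuous, hence plurisubharmonic, across this divisor.
By Bedford and Taylor~\cite{BT}, products of the currents $i\partial\dbar u_j$, with $u_j$ continuous and plurisubharmonic, are closed positive currents with no mass on divisors.
So we may integrate by parts against powers of $\omega$ on $\widehat\MC_n$, and the collisions contribute nothing.

We also need cutoff functions.
Given a compact subset of an open set $O\subset\SC$, there is $\chi\in C_c(O)$ with values in $[0,1]$, equal to $1$ near that subset and smooth on each $\widehat\MC_n$, such that
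\begin{equation}\label{cutoff}
|d\chi|^2+|\Delta\chi|\le Cn\quad\text{on }\MC_n .
\end{equation}
To construct it, take a smooth nonnegative function of the $x_a$ and of finitely many integrals $\langle\lambda,g\rangle$ with smooth $g$.
Choose it with compact support over $O$, and positive on some representative of each point of the subset.
Average it over $\PSL$ and compose with a suitable smooth function.
On compact subsets of $\XC$, the absolute values of the first and second derivatives of the result in the $z_i$ have bounded sum, by properness.
The coefficients of $\LC$ are $O(n)$ there, so~\eqref{cutoff} holds.

\medskip
\textit{The distinguished points stay apart.}
Let $\xi\in Z\setminus Z^\circ$.
Apply Proposition~\ref{minimum} to the list obtained by merging coinciding distinguished points.
It shows that, on $Z$, no cluster carries more than half of $\sum\beta_a$.
It also shows that if one cluster carries exactly half, then the remaining points form a single cluster and the shape is determined.

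Let $x_a=x_b$ at $\xi$.
Since $\gamma<0$, there are two indices $c,e$ outside their cluster.
The cross-ratio
\[y=\frac{(x_a-x_b)(x_c-x_e)}{(x_a-x_c)(x_b-x_e)}\]
is defined near $\xi$ and vanishes at $\xi$.
In particular, the continuous bijection $Z^\circ\to\MC_{0,k}$ is proper, hence a homeomorphism.

Let $Y$ be the list of all cross-ratios of distinguished points whose denominators do not vanish at $\xi$.
In a small neighborhood $O$ of $\xi$, the only point of $Z$ with $Y=Y(\xi)$ is $\xi$ itself.
Indeed, if $\xi$ has at least three clusters, then $Y$ determines the configuration of the $x_a$, and~\cite{LT} applies to the merged list.
If $\xi$ has two clusters, then $Y=Y(\xi)$ forces all points of one of them to coincide, and Proposition~\ref{minimum} applies.

Take a cutoff $\chi\in C_c(O)$ equal to $1$ near $\xi$.
Take a smooth function $\chi_1\ge0$ of $Y$, equal to $1$ near $Y(\xi)$, with support so small that $Z\cap\operatorname{supp}\chi\cap\operatorname{supp}\chi_1$ lies in the interior of $\{\chi=1\}$.
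The functions $|d\chi_1|$ and $\Delta\chi_1$ are bounded on $\operatorname{supp}\chi$ uniformly in $n$, since they involve only coefficients $a_{ij}$ with $i,j\le k$.
The terms of $\Delta(\chi\chi_1)$ containing derivatives of $\chi$ are $O(n)$ and are supported in a compact set disjoint from $Z$.
Hence, for fixed $\eta>0$,
\begin{equation}\label{parts}
\int\chi\chi_1\,\Delta|y|^{2\eta}\,d\PP_n=\int|y|^{2\eta}\Delta(\chi\chi_1)\,d\PP_n\le C .
\end{equation}

Represent $O$ by states close to a representative of $\xi$ with all distinguished points finite, and let~\eqref{nonconc} hold for them.
By symmetry assume that $\delta=|x_a-x_b|\le|x_c-x_e|$.
The quadratic differential of the covector $d\log y$ has four simple poles, and its residue at $x_a$ is $(x_a-x_b)^{-1}-(x_a-x_c)^{-1}$.
So $|q|\ge C^{-1}\delta^{-2}$ on the disk of radius $\delta$ around $x_a$.
The mean of $U_\kappa$ over this disk is at most $2\theta\log(1/\delta)+C$.
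By~\eqref{wp}, Jensen's inequality and the bound $\delta^2\le C|y|$,
\[|d\log y|^2\ge C^{-1}\delta^{2\theta-2}\ge C^{-1}|y|^{\theta-1}.\]
With $4\eta=1-\theta$ we get $\Delta|y|^{2\eta}=4\eta^2|y|^{2\eta}|d\log y|^2\ge C^{-1}|y|^{-2\eta}$.
By~\eqref{parts} and Fatou's lemma, $|y|^{-2\eta}$ is $\PP$-integrable near $\xi$.
So $\PP$ gives no mass to $\{x_a=x_b\}$ near $\xi$.
As $\xi,a,b$ were arbitrary, $\PP(Z^\circ)=1$.

\medskip
\textit{The law on $Z^\circ$.}
For $k=3$ there is nothing more to prove, so let $k'=k-3\ge1$.
Let $y_1,\dots,y_{k'}$ be cross-ratio coordinates on $\MC_{0,k}$, and put $\Theta=\bigwedge_a i\,dy_a\wedge d\overline y_a$.
On $\MC_n$, which has dimension $n+k'$,
\[\Theta\wedge\frac{\omega^n}{n!}=G\,\frac{\omega^{n+k'}}{(n+k')!},\qquad G=\det\big(\langle dy_a,dy_b\rangle\big).\]
Formula~\eqref{wp} defines $G$, independently of $n$, on all shapes with distinct $x_a$.
This function is continuous.
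Indeed, the quadratic differentials have poles only at the $x_a$, and $1/F\le A\,d(\cdot,x_a)^{2\beta_a}$ makes the integrands uniformly integrable on compact sets of shapes.
On $Z^\circ$ the Weil--Petersson volume is by definition a constant multiple of $\Theta/G$.

Let $\varpi$ be a smooth compactly supported $(2k'-1)$-form on $\MC_{0,k}$, and write $d\varpi=g\Theta$.
Take a cutoff $\chi$ supported where the $x_a$ are distinct, and equal to $1$ near the compact part of $Z^\circ$ over $\operatorname{supp}\varpi$.
By Stokes' theorem,
\[\int\chi\,g\,G\,\frac{\omega^{n+k'}}{(n+k')!}=-\int d\chi\wedge\varpi\wedge\frac{\omega^n}{n!}.\]
The form $\omega^n/n!$ is Hodge dual to $\omega^{k'}/k'!$.
So its product with $2k'$ one-forms is bounded, relative to the volume form, by $C(k')$ times the product of their lengths.
The $|dy_a|$ are bounded on $\operatorname{supp}\chi$.
By~\eqref{cutoff}, the integrand on the right is thus at most $C\sqrt n$ times the volume form, and it is supported in a compact set disjoint from $Z$.
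Dividing by the total volume and letting $n\to\infty$, we obtain $\int_{Z^\circ}gG\,d\PP=0$.

Since $\MC_{0,k}$ is connected, this applies to every smooth compactly supported $g$ with $\int g\Theta=0$.
Hence $G\,\PP$ is a constant multiple of $\Theta$, that is, $\PP$ is a multiple of the Weil--Petersson volume.
As $\PP(Z^\circ)=1$, this volume is finite and the limit does not depend on the subsequence. \qed

\section{Computation example}\label{sec:ex}

Take two distinguished singularities with total angles $\varphi_1\le\varphi_2<2\pi$.
Let $\mathbf l$ be the distance between them on the surface of unit area, which is the length function of~\cite{Ru}.
Here $2\pi m=\varphi_1+\varphi_2$ and $2\pi\gamma=\varphi_2-\varphi_1$.
By Theorem~\ref{thm3}, $\mathbf l$ converges in probability to the length of a meridian of~\eqref{sol}:
\[\mathbf l\to\sqrt{\frac{s}{2(\varphi_1+\varphi_2)}}\int_0^1\Big(x-\frac{e^{sx}-1}{e^s-1}\Big)^{-1/2}dx,\qquad
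\coth\frac s2-\frac2s=\frac{\varphi_2-\varphi_1}{\varphi_1+\varphi_2}.\]
By Theorem~\ref{thm2}, a deviation of any fixed size has probability exponentially small in $n$.
For $\varphi_1=\varphi_2=\varphi$ the limit is $\pi/\sqrt{2\varphi}$.
For $(\varphi_1,\varphi_2)=(\pi/2,\pi)$ we find $s\approx2.15$, and the limit is approximately $1.51$.

With three distinguished singularities both regimes occur.
For angle defects $(\pi,\pi,\pi)$ the limit is the double of a spherical octant, and all three distances tend to $\sqrt\pi/2\approx0.89$.
For angle defects $(3\pi/2,\pi/2,\pi/2)$ the limit is the soliton with total angles $(\pi/2,\pi)$ found above.
The distances from the first singularity to the other two tend to approximately $1.51$, while the distance between those two tends to zero.

\end{document}
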